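# The scaling exponent of multilevel polar codes over finite Abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sahebi and Pradhan proved that Arıkan's transform achieves symmetric capacity over every finite Abelian group $G$. We determine how fast. If $m$ is the exponent of $G$, the scaling exponent is $\Theta(\log^2 m)$ with absolute constants, and block length $(2\log|G|/\delta)^{O(\log^2 m)}$ suffices for a gap $\delta$ to capacity. For the upper bound we prove the entropic form of Marton's conjecture with the optimal torsion dependence $O(\log m)$, improving the $O(m^3)$ of Gowers, Green, Manners and Tao.

## 1. Introduction

Logarithms are to base 2. Implied constants are absolute unless subscripted. Throughout, $G$ is a finite Abelian group of exponent $m\ge2$, meaning that $m$ is the least positive integer with $mG=0$.

### Setting

We write a discrete memoryless channel as $W=(X\mid Y)$, with $X$ uniform on $G$. Put $H(W)=H(X\mid Y)$ and $I(W)=\log|G|-H(W)$. From two independent copies, Arıkan's transform produces
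$$W^-=(X_1-X_2\mid Y_1,Y_2),\qquad W^+=(X_2\mid X_1-X_2,Y_1,Y_2),$$
and $H(W^-)+H(W^+)=2H(W)$. Iterating gives $N=2^n$ channels $W^s$, $s\in\{-,+\}^n$.

A *multilevel polar code* [1] chooses a subgroup $K_s\le G$ and a transversal of $K_s$ for each $s$. The input of $W^s$ is a message symbol from the transversal plus a uniform dither in $K_s$ known to the decoder. The rate is $R=N^{-1}\sum_s\log[G:K_s]$.

Decoding is by successive cancellation. Let $p_s$ be the error probability of step $s$ when it is given the true earlier symbols. The block error probability lies between $\max_s p_s$ and $\sum_s p_s$. Define
$$\operatorname{gap}_N(W)=I(W)-\max\Big\{R:\ \sum_s p_s\le \tfrac14\Big\}.$$
The *scaling exponent* $\mu(G)$ is the infimum of those $\mu>0$ for which every channel on $G$ satisfies $\operatorname{gap}_N(W)\le O_W(N^{-1/\mu})$.

### Previous results

Sahebi and Pradhan [1] proved that every fixed rate below $I(W)$ is achievable with error $2^{-N^\beta}$, for any $\beta<1/2$. Park and Barg [2] treated alphabets of size $2^r$. Nasser and Telatar [3] extended multilevel polarization to quasigroups, and Nasser [4] characterized the polarizing binary operations. These theorems do not bound the block length needed for a given gap.

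For binary inputs the scaling exponent is finite [5, 6], and lies between $3.579$ [6] and $4.63$ [7]. Guruswami and Velingker [8] proved finiteness for prime alphabets $\mathbb Z_q$, using an entropy gain that is polynomially small in $q$. Błasiok et al. [9] extended this to all mixing kernels over prime fields.

Over composite alphabets, polynomial gaps are known for other constructions, namely stacks of prime-alphabet codes [8] and codes with large kernels [10]. To my knowledge, it was not known whether $\mu(G)$ is finite for every $G$, or whether $\mu(\mathbb Z_q)$ is bounded over primes $q$. On the circle, polarization can be as slow as $1/\log N$ [11].

### New results

**Theorem 1.** For every finite Abelian group of exponent $m\ge 2$,
$$\mu(G)=\Theta(\log^2 m).$$
More precisely:

**(a)** For each $0<\beta<1/2$ there is a constant $C_\beta$ with the following property. For every $G$, every channel $W$ on $G$, every $\delta\in(0,1)$ and every
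$$N=2^n\ \ge\ \left(\frac{2\log|G|}{\delta}\right)^{C_\beta\log^2m},$$
some multilevel polar code has $R\ge I(W)-\delta$ and $\sum_s p_s\le2^{-N^\beta}$.

**(b)** There is an absolute constant $C$ such that every $G$ admits a fixed channel $W$ with $\operatorname{gap}_N(W)\ge N^{-C/\log^2m}$ for all sufficiently large $N$.

Thus the order of $\mu(G)$ does not depend on the rank of $G$. It is $\Theta(1)$ for $\mathbb Z_2^r$, $\Theta(r^2)$ for $\mathbb Z_{2^r}$, and $\Theta(\log^2q)$ for prime $q$.

Part (a) rests on a new inverse theorem. For $G$-valued random variables $A,B$ with independent copies $A',B'$, the entropic Ruzsa distance is
$$d(A,B)=H(A'-B')-\tfrac12H(A)-\tfrac12H(B).$$
Let $U_K$ denote a uniform variable on a subgroup $K$.

**Theorem 2.** For every $G$-valued random variable $X^0$ there is a subgroup $K\le G$ with
$$d(X^0,U_K)\le O(\log m)\,d(X^0,X^0).$$

Gowers, Green, Manners and Tao [12, 13] proved this with $O(m^3)$ in place of $O(\log m)$. Raghavan's Freiman–Ruzsa theorem [14] leads to logarithmic dependence on $m$, but with a superlinear dependence on the distance. Linearity is what makes our exponent independent of the rank.

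The order $\log m$ is optimal. If $m$ is prime and $X^0$ is uniform on an interval of length $\lfloor\sqrt m\rfloor$ in $\mathbb Z_m$, then $d(X^0,X^0)\le1$, while both subgroups are at distance at least $\frac14\log m-O(1)$.

Our absolute constants are very large, so we do not improve the numerical bounds for binary inputs.

## 2. Proof of Theorem 2

We use the minimization and fibring method of [12]. Logarithmic entropy growth for sums of minimizers also appears in [14]. The new part is the contradiction. We show that for any almost minimal variable, dilation by small integers must create entropy. We then use $O(\log m)$ summands to build an almost minimal variable for which it does not create enough.

### 2.1 Tools

Put $\sigma(A,B)=d(A,-B)$ and $\sigma(A)=\sigma(A,A)$. Expressions such as $d(A|P,B)$ and $\sigma(A|P,B|Q)$ denote averages over independently sampled values of the conditioning variables. The following facts are standard; see [15] and [12, Appendix A].

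**(T1)** The distance $d$ is nonnegative, symmetric and translation invariant, and satisfies the triangle inequality. Hence $d(A,A)\le2\sigma(A,B)$. If $d(A,A)=0$, then $A$ is uniform on a coset of a subgroup.

**(T2)** For independent $A,B,C$ we have $H(A)\le H(A+B)$ and
$$H(A+B+C)-H(A+B)\le H(A+C)-H(A).$$
Consequently, the entropy of a sum of $r$ i.i.d. variables is concave in $r$, and
$$d(A+B,A)\le d(A,A)+\tfrac12\big(H(A+B)-H(A)\big).$$

**(T3)** $d(A|P,B)\le d(A,B)+\frac12I(A:P)$.

**(T4)** Let $T_1,\dots,T_r$ have any joint law. Let $F_1,\dots,F_r$ be independent of each other and of $T=(T_\alpha)$. Then
$$H\Big(\sum T_\alpha+\sum F_\alpha\Big)-H\Big(\sum F_\alpha\Big)\le\sum_\alpha\big(H(T_\alpha+F_\alpha)-H(F_\alpha)\big).$$
Indeed, the left side is at most $I(T:(T_\alpha+F_\alpha)_\alpha)$, and the variables $T_\alpha+F_\alpha$ are independent given $T$.

**(T5)** For any jointly distributed $A,B$,
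$$\mathbb E_z\,\sigma(A\mid A+B=z)\le3I(A:B)+2H(A+B)-H(A)-H(B).$$
This is the entropic Balog–Szemerédi–Gowers lemma [12, Lemma A.2], rewritten using $B=z-A$.

**Lemma 3 (fibring).** Let $X_1,\dots,X_n,X_1',\dots,X_n'$ be independent, and let $u_1=1,u_2,\dots,u_n$ be integers. Put $R_j=\sum_{i\le j}u_iX_i$, define $R_j'$ likewise, and put
$$I_n=I\big(R_n:(X_j+X_j')_{j\le n}\mid R_n+R_n'\big).$$
Then
$$\sigma(R_n,R_n')+I_n+\sum_{j=2}^n\sigma(X_j|R_j,\,X_j'|R_j')\le\sum_{j=1}^n\sigma(X_j,X_j').$$

*Proof.* Let $P_j=X_j+X_j'$. The vector $P$ determines $R_n+R_n'$, so
$$I_n=\sum_jH(P_j)-H(R_n+R_n')-H(P\mid R_n,R_n').$$
Expand the last entropy in decreasing order of $j$. In the $j$th term, condition additionally on all $X_i,X_i'$ with $i>j$. This gives
$$H(P\mid R_n,R_n')\ge\sum_{j\ge2}H(P_j\mid R_j,R_j').$$
Also $H(X_j|R_j)=H(X_j)+H(R_{j-1})-H(R_j)$. Thus $\sum_{j\ge2}H(X_j|R_j)=\sum_jH(X_j)-H(R_n)$, and likewise for the primed variables. Substituting into the definition of $\sigma$ proves the lemma. ∎

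### 2.2 Almost minimal variables

Let $0<\eta\le1/6$ be chosen later. By compactness, choose independent $A_1,A_2$ whose laws minimize
$$\sigma(A_1,A_2)+\eta\,d(A_1,X^0)+\eta\,d(A_2,-X^0).$$
Put $\Delta=\sigma(A_1,A_2)$. If $\Delta=0$, then $A_1$ is uniform on a coset of some subgroup $K$. Comparison with the pair $(X^0,-X^0)$ gives
$$d(X^0,U_K)\le(\eta^{-1}+2)\,d(X^0,X^0).$$
It therefore suffices to derive a contradiction from $\Delta>0$ for some $\eta$ with $\eta^{-1}=O(\log m)$. Assume from now on that $\Delta>0$.

Call $X$ **$\varepsilon$-minimal** if $\sigma(X)\le(1+\varepsilon)\Delta$ and
$$\sigma(A,B)\ge(1-\varepsilon)\Delta-\varepsilon\big(d(A,X)+d(B,X)\big)\qquad\text{for all }A,B.\tag{1}$$
By averaging, (1) also applies to conditioned variables.

**Lemma 4.** The variable $X=A_1+A_2$ is $6\eta$-minimal.

*Proof.* Minimality of the pair and the triangle inequality give
$$\sigma(A,B)\ge\Delta-\eta\,d(A,A_1)-\eta\,d(B,A_2).\tag{2}$$
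We have $d(A_i,A_i)\le2\Delta$ and $0\le H(X)-H(A_i)\le2\Delta$. By (T2) and (T3), both $d(X,A_i)$ and $d(A_i|X,A_i)$ are at most $3\Delta$. The first bound turns (2) into (1) with $\varepsilon=6\eta$.

Apply Lemma 3 with both weights $1$ to copies of $(A_1,A_2)$ and $(A_2,A_1)$. By (2) and the second bound,
$$\sigma(X)\le2\Delta-\sigma(A_1|X,A_2|X)\le(1+6\eta)\Delta.\qquad∎$$

**Lemma 5.** In Lemma 3, let all the variables be copies of an $\varepsilon$-minimal $X$, where $\varepsilon\le1$. Suppose that $H(R_j)-H(R_{j-1})\le8\Delta$ for $2\le j\le n$. Then $R_n$ is $18n\varepsilon$-minimal, and
$$|\sigma(R_n)-\Delta|\le18n\varepsilon\Delta,\qquad I_n\le27n\varepsilon\Delta.$$

*Proof.* We have $d(X,X)\le4\Delta$ and $I(X_j:R_j)=H(R_j)-H(R_{j-1})$. So (T3) gives $d(X_j|R_j,X)\le8\Delta$. By (1), each conditional $\sigma$ in Lemma 3 is at least $(1-17\varepsilon)\Delta$. Hence
$$\sigma(R_n)+I_n\le(1+18n\varepsilon)\Delta.$$
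By (T2), $d(R_n,X)\le4n\Delta$. Thus (1) implies
$$\sigma(A,B)\ge(1-9n\varepsilon)\Delta-\varepsilon\big(d(A,R_n)+d(B,R_n)\big).$$
In particular, $\sigma(R_n)\ge(1-9n\varepsilon)\Delta$. All the claims follow. ∎

### 2.3 Dilation creates entropy

Fix the absolute constants $b=128$ and $k=2^b$. Given a variable $Z$, let $S_r$ denote a sum of $r$ independent copies of $Z$. Take independent copies $Z_x$ indexed by $x\in\{0,1\}^k$, and put
$$T=\sum_x|x|\,Z_x,$$
where $|x|$ is the Hamming weight.

**Lemma 6.** If $Z$ is $\varepsilon$-minimal and $\varepsilon\le1$, then
$$H(S_{2^j})=H(Z)+j\Delta+O_j(\varepsilon\Delta)\tag{3}$$
and
$$H(T)\ge H(Z)+(k+62)\Delta-O(\varepsilon\Delta).\tag{4}$$

*Proof.* Lemma 5 applies with all weights $1$, since the increments are at most $\sigma(Z)\le2\Delta$. It gives $\sigma(S_r)=\Delta+O(r\varepsilon\Delta)$, which proves (3).

Put $S=\sum_xZ_x$ and $Y_i=\sum_{x:\,x_i=1}Z_x$, so that $T=Y_1+\dots+Y_k$. Pair the indices $x$ that differ only in coordinate $i$. Each $Y_l$ with $l\ne i$ is a function of the resulting pair sums. Lemma 5 therefore gives
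$$I\big(Y_i:(Y_l)_{l\ne i}\mid S\big)=O(\varepsilon\Delta).\tag{5}$$

Let $f(j)=H(Y_1+\dots+Y_j\mid S)$. By (3),
$$f(1)=2H(S_{2^{k-1}})-H(S_{2^k})=H(Z)+(k-2)\Delta+O(\varepsilon\Delta).$$
We prove successively for $j=1,2,4,\dots,k/2$ that
$$f(2j)\ge f(j)+\tfrac12\Delta-O(\varepsilon\Delta).\tag{6}$$
At each stage, the earlier stages give $f(j)\ge H(Z)-O(\Delta)$.

Let $A=Y_1+\dots+Y_j$ and $B=Y_{j+1}+\dots+Y_{2j}$. By (5) and the chain rule, $I(A:B\mid S)=O(\varepsilon\Delta)$. By symmetry, $H(B|S)=f(j)$.

Both $A$ and $A+B$ are sums of $O(1)$ possibly dependent copies of $Z$. Applying (T4) with the $F_\alpha$ copies of $Z$ shows that both have entropy at most $H(Z)+O(\Delta)$. Some $Z_x$ has coefficient $1$ in $A$, so (T2) gives $d(A,Z)=O(\Delta)$. Moreover,
$$H(A\mid S,A+B)=2f(j)-I(A:B\mid S)-f(2j)\ge H(Z)-O(\Delta).$$
By (T3), the conditional laws of $A$ given $(S,A+B)$ are at average distance $O(\Delta)$ from $Z$.

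Apply (1) to these laws, and apply (T5) conditionally on $S$. We obtain
$$\Delta-O(\varepsilon\Delta)\le\mathbb E_{s,z}\,\sigma(A\mid S=s,\ A+B=z)\le2f(2j)-2f(j)+O(\varepsilon\Delta).$$
This is (6). Summing its $b$ instances and using $H(T)\ge f(k)$ proves (4), since $b/2-2=62$. ∎

### 2.4 A variable that absorbs dilations

Let $L=b+\lceil\log m\rceil$. Choose a multiple $M$ of $m$ with $2^L-m<M\le2^L$, and put $c_t=\lceil2^{t-L}M\rceil$ for $t\ge0$. Then
$$c_t=2^t\ \ (t\le b),\qquad m\mid c_t\ \ (t\ge L),\qquad 0\le2^ic_t-c_{t+i}<2^i.\tag{7}$$
For $0\le t<L$ define multiplicities $r_t=3\lceil2^{-t/b}L\rceil$, and let $n=\sum_tr_t$. Since $1-2^{-1/b}\ge1/(2b)$,
$$n\le9bL,\qquad n\le6b\,r_l\ \ (l\le b),\qquad r_t\le2r_{t+i}\ \ (i\le b,\ t+i<L).\tag{8}$$
Let $u_1,\dots,u_n$ list $c_0$ repeated $r_0$ times, then $c_1$ repeated $r_1$ times, and so on. With $X_j$ independent copies of the variable $X$ of Lemma 4, define
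$$Z=\sum_{j=1}^nu_jX_j.$$

**$Z$ is almost minimal.** We check the increment hypothesis of Lemma 5. If $u_j$ repeats an earlier coefficient, then (T2) and data processing bound the increment by $\sigma(X)\le2\Delta$.

Otherwise $u_j=c_{t+1}=c_t+c_t-e$ with $e\in\{0,1\}$. The sum $R_{j-1}$ contains three distinct summands with coefficients $c_t,c_t,1$. Use these as $F_1,F_2,F_3$ in (T4), with $T_1=T_2=c_tX_j$ and $T_3=-eX_j$. Together with (T2), this bounds the increment by $2\sigma(X)+d(X,X)\le8\Delta$.

Thus $Z$ is $108n\eta$-minimal. Given a small absolute constant $\varepsilon>0$, set $\eta=\varepsilon/(972bL)$. Then $Z$ is $\varepsilon$-minimal and $\eta^{-1}=O(\log m)$.

**An upper bound on $H(T)$.** Write $Z_x=\sum_ju_jX_{x,j}$, so that
$$T=\sum_{x,j}|x|\,u_jX_{x,j}.$$
Let $t(j)$ be the level of $j$ in the list, so that $u_j=c_{t(j)}$. Using binary expansions and (7), write
$$|x|=\sum_{i=0}^bw_i(x)2^i,\qquad 2^ic_t=c_{t+i}+\sum_{l=0}^{b-1}e_{t,i,l}\,c_l,$$
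with all $w_i(x)$ and $e_{t,i,l}$ in $\{0,1\}$. Then $T$ is the sum of the $(b+1)^2$ variables
$$T_i=\sum_{x,j}w_i(x)\,c_{t(j)+i}X_{x,j},\qquad T_{i,l}=\sum_{x,j}w_i(x)\,e_{t(j),i,l}\,c_lX_{x,j}.$$
Terms with coefficient $c_t$ for $t\ge L$ vanish, because $mG=0$.

Put $Q=8b\,2^k$. By (8), each $T_i$ and each $T_{i,l}$ is a weighted sum of independent copies of $X$ that uses level $t$ at most $Qr_t$ times. Hence each can be completed to a copy of $S_Q$ by adding an independent variable.

Pad the list with zeros to have $\kappa=4b^2$ variables $T_\alpha$. Let the $F_\alpha$ be independent copies of $S_{\kappa Q}$. By concavity and (3),
$$
\begin{aligned}
H(T_\alpha+F_\alpha)-H(F_\alpha)&\le H(S_{\kappa Q+Q})-H(S_{\kappa Q})\\
&\le\frac2\kappa\big(H(S_{\kappa Q})-H(S_{\kappa Q/2})\big)=\frac{2\Delta}\kappa+O(\varepsilon\Delta).
\end{aligned}
$$
Since $\kappa^2Q=2^{k+42}$, (T4) and (3) give
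$$H(T)\le H(S_{\kappa^2Q})+2\Delta+O(\varepsilon\Delta)=H(Z)+(k+44)\Delta+O(\varepsilon\Delta).$$
For a sufficiently small absolute $\varepsilon$, this contradicts (4). Theorem 2 follows. ∎

## 3. Proof of Theorem 1(a)

### 3.1 A contracting potential

For $K\le G$ with quotient map $\pi$, define
$$a_K(W)=H(\pi X\mid Y),\qquad b_K(W)=\log|K|-H(X\mid\pi X,Y).$$
Both are nonnegative. They vanish together exactly when $W$ reveals the coset of $K$ and nothing else. Also
$$\log[G:K]=I(W)+a_K(W)-b_K(W).\tag{9}$$
We use a multilevel version of the square-root potentials of [5, 9]:
$$\Phi(W)=\min_{K\le G}\Big(\sqrt{a_K(W)}+\sqrt{b_K(W)}\Big)\le\sqrt{\log|G|}.$$

**Lemma 7.** There is an absolute $c>0$ such that every channel satisfies
$$\frac{\Phi(W^-)+\Phi(W^+)}2\le\Big(1-\frac c{\log^2m}\Big)\Phi(W).$$

*Proof.* Let $X_y$ have the law of $X$ given $Y=y$. Put
$$\Delta=H(W^-)-H(W)=\mathbb E_{y,y'}\,d(X_y,X_{y'}).$$
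Choose $y_0$ with $\mathbb E_y\,d(X_y,X_{y_0})\le\Delta$. The triangle inequality gives $d(X_{y_0},X_{y_0})\le2\Delta$. By Theorem 2, some subgroup $K$ then has $\mathbb E_y\,d(X_y,U_K)\le O(\log m)\Delta$.

Since $H(X_y-U_K)=H(\pi X_y)+\log|K|$, this expectation equals $(a_K+b_K)/2$. Therefore
$$\Phi(W)^2\le\lambda\Delta\qquad\text{with }\lambda=O(\log m).\tag{10}$$

Now take $K$ attaining $\Phi=\Phi(W)$. Write $a,b$ for its parameters at $W$, and $a^\pm,b^\pm$ for those at $W^\pm$. As in the supermartingale lemma of [1],
$$a^-+a^+\le H(\pi X_1,\pi X_2\mid Y_1,Y_2)=2a.$$
By (9), also $b^-+b^+\le2b$. This settles the case $\Phi=0$, so assume $\Phi>0$.

Again by (9), $(a^--a^+)-(b^--b^+)=2\Delta$. Hence one of the two differences has absolute value at least $\Delta$. Suppose it is the first; the other case is identical. Since $(\sqrt{a^-}+\sqrt{a^+})^2\le4a$,
$$\Big(\frac{\sqrt{a^-}+\sqrt{a^+}}2\Big)^2\le a-\frac{(\sqrt{a^-}-\sqrt{a^+})^2}4\le a-\frac{\Delta^2}{16a}.$$
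So the average of $\sqrt{a^\pm}$ is less than $\sqrt a$ by at least $\Delta^2/(32a^{3/2})$. By (10) and $a\le\Phi^2$, this decrease is at least $\Phi/(32\lambda^2)$. The average of $\sqrt{b^\pm}$ is at most $\sqrt b$ by concavity. ∎

### 3.2 Reducing the error probability

Let $p_K(W)$ be the least error probability in estimating $X\bmod K$ from $Y$. Then $p_K(W)\le a_K(W)$. The next lemma follows the approach of Arıkan and Telatar [16]. It uses a min-sum decision rule to avoid any dependence on $|G|$.

**Lemma 8.** Let $t$ be a uniform random sign word of any fixed length, and let $j(t)$ be its number of plus signs. Then
$$\Pr\big[p_K(W^t)>2^{-2^{j(t)}}\big]\le3\,p_K(W)^{1/8}.$$

*Proof.* Put $p=p_K(W)$; the case $p=0$ is immediate. Equip an estimate with a confidence $\rho\ge0$ that is a function of the output. Set $\Lambda=\rho$ if the estimate is correct and $\Lambda=-\rho$ otherwise. Then $z=\mathbb E\,2^{-\Lambda}$ bounds the error probability. Initially take $2^\rho=p^{-1/2}$, giving $z_0\le2\sqrt p$.

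At a minus step, subtract the two estimates and keep the smaller confidence. Then $\Lambda\ge\min(\Lambda_1,\Lambda_2)$, so $z$ at most doubles.

At a plus step, the known difference $X_1-X_2$ provides two estimates of the coset of $X_2$. If they agree, add their confidences. Otherwise keep the more confident estimate, with confidence $|\rho_1-\rho_2|$. In every case $\Lambda\ge\Lambda_1+\Lambda_2$, so the new value of $z$ is at most $z^2$.

Extend $t$ to an infinite random word. Let $\gamma_i$ count the minus signs preceded by exactly $i$ plus signs, and put $\Gamma=\sum_{i\ge0}2^{-i}\gamma_i$. The recursions give
$$\log(1/z_t)\ge2^{j(t)}\big(\log(1/z_0)-\Gamma\big).$$
The $\gamma_i$ are geometric, so convexity gives $\mathbb E\,2^{\Gamma/4}\le\mathbb E\,2^{\gamma_0/2}<2$. By Markov's inequality,
$$\Pr[\Gamma>\log(1/z_0)-1]\le2(2z_0)^{1/4}\le3p^{1/8}.\qquad∎$$

### 3.3 The code

Choose $\gamma\in(0,1/2)$ with $\beta':=(1-\gamma)(\frac12-\gamma)>\beta$. Split each word as $s=rt$ with $|r|=\lfloor\gamma n\rfloor$. Let $K(r)$ attain $\Phi(W^r)$. Set $K_s=K(r)$ if
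$$j(t)\ge(\tfrac12-\gamma)|t|\qquad\text{and}\qquad p_{K(r)}(W^s)\le2^{-2^{j(t)}},$$
and set $K_s=G$ otherwise.

Knowing the dither can only help the optimal decision, so $p_s\le p_{K_s}(W^s)$. Hence
$$\sum_sp_s\le N2^{-N^{\beta'}}\le2^{-N^\beta}$$
once $N$ is large in terms of $\beta$.

By (9), Lemma 8 and Hoeffding's inequality,
$$I(W)-R\le\mathbb E\,\Phi(W^r)^2+\log|G|\Big(3\,\mathbb E\,\Phi(W^r)^{1/4}+e^{-2\gamma^2|t|}\Big).$$
Lemma 7 gives $\mathbb E\,\Phi(W^r)\le\sqrt{\log|G|}\,e^{-c|r|/\log^2m}$. Using $\Phi\le\sqrt{\log|G|}$ and Jensen's inequality, we obtain, for some $c_\beta>0$,
$$I(W)-R\le O(\log^2|G|)\,N^{-c_\beta/\log^2m}.$$
Taking $C_\beta$ large proves Theorem 1(a). ∎

## 4. Proof of Theorem 1(b)

For bounded $m$, take the erasure channel with erasure probability $1/2$. By Strassen's converse [17], every code for it with error at most $1/4$ has gap $\Omega_G(N^{-1/2})$ for large $N$. We may therefore assume that $m$ exceeds a large absolute constant.

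We first work over $\mathbb Z_m$. For Gaussian noise on the line, a minus step doubles the variance and a plus step halves it. This suggests following a random walk in a window of width about $\log m$. On $\mathbb Z_m$ the recursions have small errors, and Lemma 9 below keeps these from accumulating.

### 4.1 Two parameters

Let $\omega=e^{2\pi i/m}$. Let $\tilde X$ be a conditionally independent copy of $X$ given $Y$, and let $D\in(-m/2,m/2]$ represent $\tilde X-X$. Define
$$u(W)=\mathbb ED^2,\qquad F(W)=\mathbb E\big|\mathbb E[\omega^X|Y]\big|^2=\mathbb E\cos\frac{2\pi D}m,\qquad V(W)=\frac1{F(W)}-1.$$
Elementary bounds on the cosine give
$$V\ge8u/m^2,\qquad\text{and}\qquad V\le40u/m^2\ \text{ if }u\le m^2/40.\tag{11}$$
By Cauchy–Schwarz, $V$ is the least variance of $f(Y)\omega^{-X}$ among complex functions $f$ for which this variable has mean $1$.

Let $J(W)\in[0,\infty]$ be the least constant such that, for all real $\varphi$ and both signs,
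$$\big|\mathbb E[\varphi(X\pm1,Y)-\varphi(X,Y)]\big|^2\le J\,\mathbb E\varphi(X,Y)^2.$$
If $J<\infty$, there are mean-zero functions $g_\pm(X,Y)$ with $\mathbb Eg_\pm^2\le J$ and
$$\mathbb E\varphi(X\pm1,Y)=\mathbb E[(1+g_\pm)\varphi(X,Y)].$$

These parameters satisfy
$$
\begin{aligned}
V(W^-)&=(1+V)^2-1,&V(W^+)&\le V/2,\\
J(W^-)&\le J/2,&J(W^+)&\le(1+J)^2-1.
\end{aligned}\tag{12}
$$
The first relation holds because $F(W^-)=F^2$. For the second, use the function $\frac12\big(f(Y_1)\omega^{-(X_1-X_2)}+f(Y_2)\big)$. For the third, a unit shift of $X_1-X_2$ is represented by the weight $1+\frac12\big(g_\pm(X_1,Y_1)+g_\mp(X_2,Y_2)\big)$. For the fourth, shift both inputs, using the product of their weights.

Call $W$ **unpolarized** if $V\le1$ and $J\le1$. For such a channel, Pinsker's inequality and Cauchy–Schwarz give
$$I(W)\ge F/2\ge\tfrac14,\qquad\Pr[(X+1,Y)\in\mathcal A]\le\sqrt{2\Pr[(X,Y)\in\mathcal A]}\tag{13}$$
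for every set $\mathcal A$. Apply the second inequality to the error set of an optimal estimator of $X$. Its error probability $p$ satisfies $1-p\le\sqrt{2p}$. Hence an unpolarized channel also has $u\ge p\ge1/4$.

### 4.2 Restarting the walk

Put $\ell=\lfloor(\log m)/20\rfloor$ and $\rho=2^\ell$.

**Lemma 9.** There is an absolute constant $C_0$ such that the following holds for large $m$. If $V(W)\le\rho^4/m^2$ and $J(W)\le1/10$, then some word of length at most $70\ell$ takes $W$, through unpolarized channels, to a channel with
$$V\le C_0\rho^2/m^2,\qquad J\le C_0/\rho^2.\tag{14}$$

*Proof.* Put $a=\rho^5$ and $M=a^6$.

*Step 1: two plus steps control the tails.* By (12), $W'=W^{++}$ is unpolarized. Thus $u=u(W')$ satisfies $1/4\le u\le\rho^4$.

Since $u(W)\le\rho^4$, the channel $W$ has an estimator with mean squared circular error at most $\rho^4$. The output of $W'$ therefore gives four such estimates of its input, with independent errors.

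Take the centre of a smallest ball in $\mathbb Z_m$ containing three of these estimates. If three errors are at most $t$, this centre is within $2t$ of the input. Its error thus exceeds $2t$ with probability at most $6\rho^8/t^4$. For $W'$ it follows that $\Pr[|D|>4t]\le12\rho^8/t^4$. Integrating,
$$v:=\mathbb E\big[D^2\mathbf 1_{|D|\le a}\big]\ge u-O(\rho^8/a^2)\ge u/2\ge1/8.$$

*Step 2: minus steps smooth the channel.* Apply $\log(2M)$ minus steps to $W'$, obtaining $W''$. Its input is
$$S=X_1+\dots+X_M+B,\qquad B=-X_{M+1}-\dots-X_{2M},$$
where the $(X_i,Y_i)$ are independent copies of $W'$. Its output consists of all the $Y_i$. We claim that
$$J(W'')=O\big(1/(Mu)\big).\tag{15}$$
We use Stein's method of exchangeable pairs. Suppress the output from the notation, suppose $\mathbb E\varphi(S)^2\le1$, and write $\nabla\varphi(S)=\varphi(S+1)-\varphi(S)$.

Split the summands of $B$ into $a$ equal groups. Let $g_j$ be the average of $g_-(X_i,Y_i)$ over group $j$. The $g_j$ are independent and have mean zero, with $\mathbb Eg_j^2\le a/M$. The weight $1+g_j$ shifts the contribution of group $j$ to $B$ by $1$.

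For integers $0\le t\le a$, orthogonality gives
$$\Big\|\prod_{j\le t}(1+g_j)-1-\sum_{j\le t}g_j\Big\|_2^2\le\Big(1+\frac aM\Big)^t-1-\frac{ta}M\le\Big(\frac{a^2}M\Big)^2.$$
So every function $\psi$ of $B$ and the last $M$ outputs satisfies
$$\big|\mathbb E[\psi(B+t)-\psi(B)-t\nabla\psi(B)]\big|\le\frac{a^2}M\|\psi(B)\|_2.\tag{16}$$

For $i\le M$, resample $X_i$ given $Y_i$ to get $\tilde X_i$, and let $D_i$ represent $\tilde X_i-X_i$. Put
$$h_i=D_i\mathbf 1_{0<D_i\le a},\qquad k_i=D_i\mathbf 1_{|D_i|\le a}.$$
Exchanging $X_i$ and $\tilde X_i$ shows that
$$\mathbb E\big[h_i\big(\varphi(S+D_i)-\varphi(S)\big)\big]=-\mathbb E[k_i\varphi(S)].$$
Apply (16) conditionally on all variables with index at most $M$. It shows that the left side is within $a^3/M$ of $\mathbb E[h_i^2\nabla\varphi(S)]$.

The $k_i$ are independent, with mean zero and variance $v$. Averaging over $i$ and putting $\tau=M^{-1}\sum_ih_i^2$, we get
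$$\big|\mathbb E[\tau\nabla\varphi(S)]\big|\le\sqrt{v/M}+a^3/M.$$
Here $\mathbb E\tau=v/2$ and $\operatorname{Var}\tau\le a^4/M$. Since $\tau$ is independent of the last $M$ copies,
$$\big|\mathbb E[(\tau-v/2)\nabla\varphi(S)]\big|=\big|\mathbb E[(\tau-v/2)\,g_1\,\varphi(S)]\big|\le a^3/M.$$
As $a^3=\sqrt M$ and $v\ge1/8$, these two bounds give
$$|\mathbb E\nabla\varphi(S)|\le\frac{2(\sqrt v+2)}{v\sqrt M}=O\big((Mv)^{-1/2}\big).$$
The shift by $-1$ is treated in the same way. Since $v\ge u/2$, this proves (15).

*Step 3: plus steps restore the scale.* We have $Mu\le\rho^{34}\le m^{1.7}$. So (11) and (12) give $V(W'')\le160Mu/m^2$. Apply $\lfloor\log(Mu/\rho^2)\rfloor$ plus steps. By (12) and (15), the result has $V\le320\rho^2/m^2$ and $J=O(\rho^{-2})$.

The total length is at most $2+(30\ell+1)+32\ell\le70\ell$. The same recursions show that every intermediate channel is unpolarized. ∎

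### 4.3 Many channels remain unpolarized

Start from a channel satisfying (14) and apply $\ell^3$ random signs. Let $\xi_t$ be the number of minus signs less the number of plus signs up to time $t$. Suppose $|\xi_t|\le\ell$ throughout. Induction using (12) gives
$$V_t\le2C_0\,2^{\xi_t}\rho^2/m^2,\qquad J_t\le2C_0\,2^{-\xi_t}/\rho^2.$$
Indeed, both bounds are at most $2C_0/\rho$, so the quadratic terms in (12) contribute a total factor at most $(1+C_0/\rho)^{\ell^3}\le2$. All these channels are unpolarized, and the last one satisfies the hypotheses of Lemma 9.

Put $\theta=\pi/(2\ell+2)$. The process $\cos(\theta\xi_t)/\cos^t\theta$, stopped when $|\xi_t|=\ell+1$, is a martingale. Hence the walk stays in the window with probability at least
$$(\cos\theta)^{\ell^3}=2^{-O(\ell)}.$$
With probability at least $2^{-70\ell}$, the next signs spell the word of Lemma 9 and restore (14). Each such cycle takes at least $\ell^3$ steps and has probability at least $2^{-O(\ell)}$.

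Now let $W$ be the additive channel on $\mathbb Z_m$ whose noise has probabilities proportional to $e^{-|x|/10}$, where $|x|$ is the circular distance to $0$. It has $J\le(e^{1/10}-1)^2<1/10$ and $u=O(1)$, so Lemma 9 applies. Following its word by $\lceil n/\ell^3\rceil$ cycles shows that, for every $n$,
$$\Pr_{s\in\{-,+\}^n}[W^s\text{ is unpolarized}]\ge m^{-O(1)}N^{-O(1/\log^2m)}.\tag{17}$$

### 4.4 The loss in rate

Write $G=\mathbb Z_m\times G'$, and use this channel on the first coordinate, ignoring the second. Every synthetic channel also ignores the second coordinate of its input. Call $s$ unpolarized if the corresponding channel on $\mathbb Z_m$ is. Consider any multilevel polar code with $\sum_sp_s\le1/4$.

Suppose $s$ is unpolarized and $K_s\ne G$. The dither is a function of the input of $W^s$, so step $s$ errs on a set $\mathcal A$ of input–output pairs. For each output, at most $|K_s|\le|G|/2$ inputs are decoded correctly. Some translation of the input therefore gives $\mathcal A$ probability at least $1/2$.

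Translations in $G'$ preserve the joint law. Iterating (13) at most $m$ times gives $1/2\le2p_s^{2^{-m}}$, so $p_s\ge4^{-2^m}$. Hence all but $O_G(1)$ unpolarized indices have $K_s=G$. At each of these, (13) gives
$$I(W^s)-\log[G:K_s]\ge1/4.$$

At every other index, Fano's inequality gives
$$I(W^s)-\log[G:K_s]\ge-h(p_s)-p_s\log|G|,$$
where $h$ is the binary entropy function. Averaging over $s$, and using (17) and the concavity of $h$,
$$I(W)-R\ge m^{-O(1)}N^{-O(1/\log^2m)}-O_G\Big(\frac{\log N}N\Big).$$
Since $m$ is large, the first term dominates as $N\to\infty$. This proves Theorem 1(b). Together with part (a), it gives $\mu(G)=\Theta(\log^2m)$. ∎
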